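\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\title[Totally non-spin manifolds]{On positive scalar curvature for totally non-spin manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}
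\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\scal}{\operatorname{scal}}

\begin{document}

\begin{abstract}
Rosenberg conjectured that a closed manifold of dimension at least five with finite fundamental group and non-spin universal cover carries a metric of positive scalar curvature. For every finite group, this is proved in all but finitely many dimensions, without any orientability assumption. The result extends to all groups with a cocompact classifying space for proper actions. The proof uses a detection argument for the tower that relates geometric to homotopical equivariant bordism.
\end{abstract}
\maketitle

\section{Introduction}

A connected manifold is \emph{totally non-spin} if its universal cover has no spin structure. Gromov and Lawson \cite{GL} showed that a closed, simply connected, non-spin manifold of dimension at least five has a metric of positive scalar curvature (\emph{psc}). Rosenberg \cite{Ros} conjectured the same for closed totally non-spin manifolds of dimension at least five with finite fundamental group; see also \cite[Conjecture 1.9]{Stolz}. We prove that, for every finite group $\Gamma$, there is an integer $n(\Gamma)$ such that the conjecture holds for all manifolds with fundamental group $\Gamma$ and dimension at least $n(\Gamma)$, orientable or not (Corollary \ref{cor:finite}). The same conclusion holds whenever $\Gamma$ has a cocompact classifying space for proper actions (Theorem \ref{thm:main}). The bound is not effective, and the conjecture is not decided here in the finitely many dimensions below it.

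Earlier results concern groups whose homology can be described explicitly. Rosenberg \cite{Ros} treated groups with cyclic Sylow subgroups; see also Kwasik and Schultz \cite{KS}. Elementary abelian groups were studied by Botvinnik and Rosenberg \cite{BR1,BR2}, Joachim \cite{Joachim} and Hanke \cite{Hanke16}. The closest result is that of Hanke \cite{Hanke21}, which covers abelian groups of odd order once the dimension exceeds the rank. All of these proofs construct generators from lens spaces and projective spaces. No such generators are available for a general finite $2$-group, and none are used here.

Our strategy has a parallel in Powell's study of detection in the Postnikov tower of $KO$ \cite{Powell}, which builds on work of Bruner and Greenlees \cite{BG}. There, a connective theory is placed in a tower over a periodic one, and the classes that the periodic theory does not see are controlled by ordinary cohomology. Here the connective theory is geometric equivariant bordism with psc singularities, and the periodic theory is obtained by inverting the classes of representation discs. Section \ref{sect:detect} proves the abstract result: if a finitely generated torsion theory maps to the periodic theory, then its homotopy orbit classes have finite image in the connective theory (Theorem \ref{thm:detect}). The use of local cohomology follows Greenlees \cite{Greenlees}, and detection at associated primes is modelled on Henn, Lannes and Schwartz \cite{HLS}. Section \ref{sect:geometry} shows, by equivariant surgery, that a bordism class which dies in the connective theory has a psc representative.

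It remains to map ordinary Borel cohomology to the periodic theory. Non-equivariantly, $H\Z$ is obtained from $MU$ by killing polynomial generators, and these can be chosen to have psc. In Section \ref{sect:cocycle} the generators are lifted to equivariant classes, using Lazard's lemma in a basis of Carlitz polynomials. Section \ref{sect:quotient} shows that killing these lifts produces Borel cohomology, modulo $p$ and up to a harmless localization.

This suffices at odd primes. At the prime two, oriented bordism classes need not be complex, and a further argument is required. It is given in Section \ref{sect:two}, using Wall's calculation of oriented bordism. The main results are deduced in Section \ref{sect:main}.

\section{Abstract detection}
\label{sect:detect}

Throughout, $T$ is a torus of rank $N$ and $p$ is a prime. For a genuine $T$-spectrum, $\pi_*$ means $\pi_*^T$. Tensor products of modules are derived.

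In this section, $\m$ is any $E_\infty$ ring $T$-spectrum equipped, for each character $\chi$, with a class $u_\chi\colon S^2\to S^\chi\wedge\m$ which restricts to the unit over $\ker\chi$. Write $a_\chi\colon S^0\to S^\chi$ for the inclusion, and fix a finite set $\Xi$ generating the character group. For an $\m$-module $F$, multiplication by $u=\prod_{\chi\in\Xi}u_\chi$ gives a tower whose colimit is denoted by $F[u^{-1}]$. The ring
\[
\Lambda=\Z[c_\chi\mid\chi\in\Xi],\qquad c_\chi=a_\chi/u_\chi,
\]
acts on $\pi_*F[u^{-1}]$. Let $\fc\subset\Lambda$ be the ideal generated by the $c_\chi$.

\begin{nota}
Put $F_\fr=ET_+\wedge F$. Since $u$ is a non-equivariant equivalence, there is a natural map
\[
\varepsilon\colon\pi_*F[u^{-1}]_\fr\cong\pi_*F_\fr\longrightarrow\pi_*F .
\]
\end{nota}

The class $u_\chi$ is an equivalence after smashing with $S(\infty\chi)_+$. Hence the map $S(\infty\chi)_+\wedge\m\to\m$ is the inclusion
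\begin{equation}\label{eq:cech}
\operatorname{fib}\bigl(\m[u_\chi^{-1}]\to\m[(a_\chi u_\chi)^{-1}]\bigr)
\longrightarrow
\operatorname{fib}\bigl(\m[u_\chi^{-1}]\oplus\m[a_\chi^{-1}]\to\m[(a_\chi u_\chi)^{-1}]\bigr).
\end{equation}
Let $\cP=(\mathbb{P}^1_\Z)^\Xi$, with coordinates $(a_\chi:u_\chi)$. It contains $\operatorname{Spec}\Lambda$ as an open set. The homotopy groups of the localizations of $F$ corresponding to the standard affine charts form a graded quasi-coherent sheaf $\widetilde F$ on $\cP$. Tensoring the maps \eqref{eq:cech} together, and with $F$, gives a map of spectral sequences with finitely many columns:
\begin{equation}\label{eq:ss}
\bigl(H^s_\fc(\pi_*F[u^{-1}])\Rightarrow\pi_{*-s}F_\fr\bigr)
\longrightarrow
\bigl(H^s(\cP;\widetilde F)\Rightarrow\pi_{*-s}F\bigr).
\end{equation}
It converges to $\varepsilon$, and on $E_2$ it is the map which forgets supports.

\begin{nota}
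Call $f\in\Z[a_\chi,u_\chi\mid\chi\in\Xi]$ \emph{homogeneous} if it is homogeneous in each pair $(a_\chi,u_\chi)$ and also for the total degree in the $u_\chi$. Let $F(f)\to F$ be the fibre of multiplication by $f$. For a finite sequence $\mathbf f$ of homogeneous polynomials, define $F(\mathbf f)\to F$ by iteration. Let $V(\mathbf f)\subset\cP$ be the zero locus and $d(\mathbf f)$ its dimension.
\end{nota}

Each member of $\mathbf f$ acts nilpotently on the sheaf of $F(\mathbf f)$, which is therefore supported on $V(\mathbf f)$. By Grothendieck's vanishing theorem, both spectral sequences \eqref{eq:ss} for $F(\mathbf f)$ vanish for $s>d(\mathbf f)$. Thus there are natural edge maps from the column $s=d(\mathbf f)$ to the abutments.

\begin{defn}
An $\m[u^{-1}]$-module $E$ is \emph{small} if $\pi_*E$ is finitely generated over $\Lambda$ and is annihilated by a power of $p$.
\end{defn}

\begin{lem}\label{lem:detect}
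If $E$ is small, there are finitely many sequences $\mathbf f$, with each $V(\mathbf f)$ lying in the fibre of $\cP$ over $p$, such that the maps
\[
H^{d(\mathbf f)}_\fc(\pi_*E(\mathbf f))\longrightarrow\pi_*E(\mathbf f)_\fr\longrightarrow\pi_*E_\fr
\]
are jointly surjective.
\end{lem}

\begin{proof}
We prove the dual detection statement. Write $(-)^\vee$ for graded Pontryagin duality and put $D(E)=(\pi_*E_\fr)^\vee$. Apply graded local duality \cite[\S\S3.5--3.6]{BH} to the quotients of the $p$-adic filtration of $\pi_*E$. It shows that $H^s_\fc(\pi_*E)^\vee$ is finitely generated over $\Lambda$, of dimension at most $s$. Hence $D(E)$ is finitely generated. The same holds for each $E(\mathbf f)$, which is again small.

Let $\fp$ be an associated prime of $D(E)$; it is homogeneous and contains $p$. The socle $\Sigma_\fp$ of $D(E)_\fp$ has finite length. Choose homogeneous $f_1,\dots,f_t$ whose zero locus is the closure in $\cP$ of $\operatorname{Spec}\Lambda/\fp$, and denote their dehomogenizations, which lie in $\fp$, by the same letters.

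The kernel of $D(E)\to D(E(f_1^k))$ is $f_1^kD(E)$. By Krull's intersection theorem, its localization at $\fp$ meets $\Sigma_\fp$ trivially for large $k$. Repeat this with the image of $\Sigma_\fp$ and with $f_2,\dots,f_t$. The result is a sequence $\mathbf f$ of powers of the $f_i$ such that $\Sigma_\fp$ embeds in $D(E(\mathbf f))_\fp$.

Put $d=d(\mathbf f)=\dim\Lambda/\fp$. The kernel of $D(E(\mathbf f))\to H^d_\fc(\pi_*E(\mathbf f))^\vee$ is filtered by subquotients of the modules $H^s_\fc(\pi_*E(\mathbf f))^\vee$ with $s<d$, so it vanishes at $\fp$. Thus $\Sigma_\fp$ is detected by the dual of the edge map.

Do this for each of the finitely many associated primes. The common kernel of the resulting maps is a submodule of $D(E)$ without associated primes, hence is zero.
\end{proof}

\begin{thm}\label{thm:detect}
Let $F$ be an $\m$-module and $E\to F[u^{-1}]$ a module map, with $E$ small. Then the composite
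\[
\pi_*E_\fr\longrightarrow\pi_*F[u^{-1}]_\fr\xrightarrow{\ \varepsilon\ }\pi_*F
\]
has finite image. In particular, it vanishes in all sufficiently large degrees.
\end{thm}

\begin{proof}
It suffices to treat the image of $H^d_\fc(\pi_*E(\mathbf f))$ for one of the sequences of Lemma \ref{lem:detect}, where $d=d(\mathbf f)$. By naturality of the edge maps, its map to $\pi_*F$ factors through
\[
H^d_\fc(\pi_*E(\mathbf f))\longrightarrow H^d\bigl(\cP;\widetilde{F(\mathbf f)}\bigr).
\]
The image of $\pi_*E(\mathbf f)$ is a coherent subsheaf of $\widetilde{F(\mathbf f)}$ over $\operatorname{Spec}\Lambda$. It extends to a coherent subsheaf $\mathscr C$ over $\cP$, and the displayed map factors through $H^d(\cP;\mathscr C)$. This group is finitely generated by Serre's finiteness theorem. It is annihilated by a power of $p$, so it is finite.
\end{proof}

\section{Background on the spectra associated to equivariant bordism}
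\label{sect:background}

From now on, $\m$ is the Thom spectrum $\mathbf{mU}$ of \cite[\S6.1]{Schwede}. Its value at a complex representation $U$ is the Thom space over the Grassmannian of subspaces $L\subset U\oplus\C^\infty$ with $\dim L=\dim U$. Let $\s$ be the oriented analogue, formed from real subspaces $L\subset U\oplus\R^\infty$ together with an orientation of $L\oplus U$.

There is a map of $E_\infty$ rings $\m\to\s$. The underlying Borel $T$-spectra are $MU$ and $MSO$ with trivial action. The class $u_\chi$ is the Pontryagin--Thom class of the disc $D(\chi)$. Inverting all the $u_\chi$ gives rings $\M\to\bS$, where $\M$ is tom Dieck's homotopical complex bordism spectrum and $a_\chi/u_\chi$ is the Euler class $e(\chi)$.

\begin{nota}
Except in Section \ref{sect:geometry}, spectra are localized at $p$. Put $A=\pi_*\M$; this ring is countable. Geometric fixed points are denoted by $\Phi^B$.
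\end{nota}

The following facts are standard; see also \cite{Hausmann}.
\begin{enumerate}
\item[(M1)] For every closed subgroup $B\subset T$, the ring $\pi_*^B\M$ is concentrated in even degrees \cite{Comezana}. Hence the Euler classes of a basis of the characters of $T/B$ form a regular sequence in $A$, with quotient $\pi_*^B\M$.
\item[(M2)] For finite $B$, inverting the Euler classes $e_\chi$ of the non-trivial characters of $B$ in $\pi_*^B\M$ gives
\[
\pi_*\Phi^B\M=MU_*[e_\chi^{\pm1},b_{\chi,i}\mid\chi\neq1,\ i\geq1].
\]
Here $e(\chi\otimes L)=e_\chi+\sum_i b_{\chi,i}\,e(L)^i$ on $\C P^\infty$ with trivial action \cite{tD}.
\item[(M3)] Let $\mathbb P$ be the projective space of a complete complex universe, with a complete flag $V_1\subset V_2\subset\cdots$. Then $\M_*(\mathbb P^k)$ is free over $A$ on the classes of the manifolds $P(V_{i_1})\times\dots\times P(V_{i_k})$, and $\M^*(\mathbb P^k)$ is its dual \cite{CGK}.
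\end{enumerate}

Every orbit of $T$ is a product of circles $S(\chi)$, and $S^\chi\wedge\M\simeq\Sigma^2\M$. So $\M$ generates its category of modules. Writing $\bA=\M^T$, it follows that
\begin{equation}\label{eq:phi}
\Phi^BY\simeq\Phi^B\M\otimes_{\bA}Y^T
\end{equation}
for every $\M$-module $Y$.

\begin{nota}\label{nota:psc}
Let $\fa\subset A$ be the ideal generated by the closed stably complex $T$-manifolds that carry an invariant psc metric. Choose a list $Z=(Z_1,Z_2,\dots)$ of such manifolds which generates $\fa$ and in which each term occurs infinitely often. Put
\[
R=\M/(Z_1,Z_2,\dots).
\]
Koszul quotients of this kind are discussed in Appendix \ref{sect:koszul}.

Let $\fa_0\subset\fa$ be the ideal generated by the bundles $P(1\oplus L)$, where $L$ is an equivariant line bundle over some $P(V)$. These bound oriented disc bundles, so $\fa_0$ maps to zero in $\pi_*\bS$.
\end{nota}

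\section{Bordism and positive scalar curvature}
\label{sect:geometry}

\begin{nota}\label{nota:X}
Let $X$ be a finite $T$-complex with finite isotropy groups, and let $\sigma$ be a real equivariant line bundle on $X$. Write $\Omega_n(X_{hT};\sigma)$ for the bordism group of closed manifolds $f\colon M^n\to X_{hT}$ with an orientation of $TM\oplus f^*\sigma$. A class is \emph{positive} if it has a psc representative. The positive classes form a subgroup.

Let $V$ be the sum of two copies of a faithful complex representation of $T$. Put $\eta=\sigma\oplus V$, and let $\X$ be the Thom spectrum over $X$ of the virtual bundle $\operatorname{rk}\eta-\eta$.
\end{nota}

Since $V$ is oriented, passage to principal $T$-bundles identifies
\[
\Omega_n(X_{hT};\sigma)\cong\pi_{n+N}(\s\wedge\X)_\fr .
\]
An \emph{$\eta$-manifold} is a compact $T$-manifold $P$ with an equivariant map $f\colon P\to X$ and a stable isomorphism $TP\oplus\R^l\cong\xi\oplus f^*\eta$, where $\xi$ is an invariantly oriented $T$-vector bundle. Given closed stably complex $T$-manifolds $Z_1,\dots,Z_k$, one can allow singularities of these types in the sense of Baas \cite{Baas}. Then $P$ has faces $\partial_jP=P_j\times Z_j$, compatibly at the corners. On $\partial_jP$, the map $f$ factors through $P_j$ and the tangential structure is a product.

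\begin{prop}\label{prop:PT}
The Pontryagin--Thom construction identifies the bordism groups of $\eta$-manifolds with singularities $Z_1,\dots,Z_k$ with $\pi_*\bigl(\s/(Z_1,\dots,Z_k)\wedge\X\bigr)$.
\end{prop}

\begin{proof}
We use the isotropy separation argument of \cite[Theorem 6.2.33]{Schwede}. First let $k=0$. Both sides are homology theories on $T$-spaces over $X$. It therefore suffices to compare the relative groups for two families which differ by one finite subgroup $B$.

A relative geometric cycle is determined up to bordism by a tubular neighbourhood of its $B$-fixed set $Q$. As $T$ is abelian, $Q$ is a closed free $T/B$-manifold over $X^B$. It carries an oriented $T$-bundle $\xi$ and an isomorphism $TQ\oplus\R^l\cong\xi^B\oplus\eta^B$. Its normal bundle is the part of $\xi\oplus\eta$ on which $B$ acts non-trivially. All such data arise, by taking disc bundles.

The relative homotopy groups are those of $E(T/B)_+\wedge\Phi^B(\s\wedge\X)$. A $B$-invariant subspace $L\subset U\oplus\R^\infty$ is determined by $L^B$ and by the complement of its non-trivial part in the non-trivial part of $U$. As $U$ grows, this complement becomes the universal non-trivial part of $\xi$. Thus $\Phi^B(\s\wedge\X)$ is the Thom spectrum for the data just listed. The comparison map is the classical Pontryagin--Thom isomorphism for free actions.

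For $k>0$, fix collapse maps for the $Z_j$ and use product embeddings along the faces. The construction then takes values in the total cofibre of the cube of multiplications by the $Z_j$, which is $\s/(Z_1,\dots,Z_k)\wedge\X$. It carries Baas's exact sequence for $Z_k$ to the exact sequence of the cofibre of $Z_k$. The five lemma completes the induction on $k$.
\end{proof}

The first step of the next proof is a version of the constructions of F\"uhring \cite{Fuehring} and Hanke \cite{Hanke21} for Baas--Sullivan singularities.

\begin{prop}\label{prop:geometry}
Suppose that $Z_1,\dots,Z_k$ have invariant psc metrics and that $n\geq5$. If $x\in\Omega_n(X_{hT};\sigma)$ maps to zero in $\pi_*\bigl(\s/(Z_1,\dots,Z_k)\wedge\X\bigr)$, then $x$ is positive.
\end{prop}

\begin{proof}
Represent $x$ by a closed free $T$-manifold $P_0$. By Proposition \ref{prop:PT}, there is an $\eta$-manifold $P$ with corners whose boundary is the disjoint union of $P_0$ and $\bigcup_j\partial_jP$.

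\emph{The faces.} For each set $I$ of indices, the corresponding corner has a collar $P_I\times\prod_{j\in I}Z_j\times[0,1)^I$. By downward induction on $I$, choose an invariant metric on $P$ which is a product on these collars, with the given metrics on the $Z_j$. Extend the collar coordinates $t_j$ by the value $1$.

Let $\rho\colon[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. For small $\delta>0$, multiply lengths in $Z_j$ by $\delta^{\rho(t_j)}$. Let $\psi$ be smooth, with $\psi(0)=0$, $\psi'>0$ on $[0,\frac12)$ and $\psi=1$ on $[\frac12,1]$. Put
\[
W=\Bigl\{\prod_j\psi(t_j)\geq\tfrac12\Bigr\},\qquad Y=\Bigl\{\prod_j\psi(t_j)=\tfrac12\Bigr\}.
\]
Then $W$ is a smooth $T$-bordism from $Y$ to $P_0$.

Locally, $Y$ is a warped product with fibres $Z_j$, $j\in I$, over a base whose metric is independent of $\delta$. Hence, uniformly on $Y$,
\[
\scal_Y=\sum_{j\in I}\delta^{-2\rho(t_j)}\scal_{Z_j}+O(\log^2\delta).
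\]
At each point of $Y$ some $t_j$ is less than $\frac12$. So $\scal_Y>0$ for small $\delta$.

\emph{The non-free orbits.} At a point with isotropy group $B\neq1$, the tangent representation contains the non-trivial part of $V|_B$. Thus every non-free stratum of $W$ has codimension at least four. By \cite[Lemmas 10--13]{Hanke08}, there is a special equivariant Morse function on $W$, increasing from $Y$ to $P_0$, whose non-free handles come first and have codimension at least four.

Equivariant surgery of codimension at least three preserves the existence of an invariant psc metric \cite{BB}, \cite[Theorem 2]{Hanke08}. So the level set $P_1$ just above the non-free handles has such a metric. The gradient flow preserves isotropy groups, and both $P_0$ and the remaining critical orbits are free. Therefore the bordism from $P_1$ to $P_0$ is free, and $M=P_1/T$ represents $x$.

\emph{The quotient.} This step is due to B\'erard Bergery \cite{BB}. If $\phi$ is the logarithm of the orbit volume, O'Neill's formula \cite[9.37]{Besse} gives
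\[
0<\scal_{P_1}\leq\scal_M-2\Delta\phi-|d\phi|^2 ,
\]
where $\Delta=\operatorname{div}\operatorname{grad}$. Multiplying by $w^2$ and integrating by parts gives $\int_M(4|dw|^2+\scal_Mw^2)>0$ for all functions $w\neq0$. The conformal Laplacian of $M$ is therefore positive, and $M$ has a psc metric.
\end{proof}

\section{A cocycle calculation}
\label{sect:cocycle}

For an $A$-module $Q$, put $\cO_k(Q)=\operatorname{Hom}_A(\M_*(\mathbb P^k),Q)$. By (M3), this is an exact functor of $Q$. The failure of Euler classes to be additive is measured by
\[
\Theta=e(L\otimes L')-e(L)-e(L')\in\M^*(\mathbb P^2)=\cO_2(A),
\]
where $L,L'$ are the tautological bundles on the two factors of $\mathbb P^2=\mathbb P\times\mathbb P$.

\begin{lem}\label{lem:additive}
One has $e(L)+e(L^{-1})\in\cO_1(\fa_0)$ and $\Theta\in\cO_2(\fa)$.
\end{lem}

\begin{proof}
Write $[E]$ for the push-forward of $1$ along a projective bundle $P(E)$. Consider first the universal case, in which $L,L'$ are the standard characters of a torus of rank two. Non-trivial Euler classes are then non-zero-divisors, by (M1). The fixed point formula \cite{tD} gives
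\[
e(L)+e(L^{-1})=[1\oplus L]\,e(L)e(L^{-1}),
\]
so that $e(L)/e(L^{-1})=[1\oplus L]e(L)-1$. It also gives
\[
[1\oplus L\oplus LL']=\frac1{e(L)e(LL')}+\frac1{e(L^{-1})e(L')}+\frac1{e((LL')^{-1})e(L'^{-1})}.
\]
Multiply this by $e(L)e(L')e(LL')$. It follows that $\Theta$ lies in the ideal generated by $[1\oplus L\oplus LL']$, $[1\oplus L]$, $[1\oplus L']$ and $[1\oplus LL']$.

These identities pull back to arbitrary pairs of equivariant line bundles. The values of $[E]$ on the basis of (M3) are projective bundles over products of projective spaces. These have invariant psc metrics, obtained by shrinking the fibres, and the lemma follows.
\end{proof}

\begin{nota}
Let $k_0=H^*(BT;\F_p)=\F_p[c_1,\dots,c_N]$, and let $I$ be the kernel of the natural surjection $A\to k_0$. For degree reasons, $\fa\subset I$.
\end{nota}

\begin{prop}\label{prop:generators}
There are elements $y_n\in\fa$ of degree $2n$, for $n\geq1$, such that:
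\begin{enumerate}
\item the underlying classes $x_n$ of the $y_n$ are polynomial generators of $MU_*$ over $\Z_{(p)}$;
\item $\Theta$ vanishes in $\cO_2\bigl(A/(I^2,y_1,y_2,\dots)\bigr)$;
\item if $p=2$, then $y_{2^k-1}\in\fa_0$ for all $k\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0\leq j\leq N$, let $\phi_j(t)=\prod_w(t-w)$, where $w$ runs over the $\F_p$-span of $c_1,\dots,c_j$. For $j>N$, put $\phi_j=\phi_{j-1}^p$. These polynomials are additive and monic of degree $p^j$. Following Carlitz \cite{Carlitz}, put $\gamma_m=\prod_j\phi_j^{m_j}$, where $m=\sum m_jp^j$ is the expansion in base $p$. Then $\gamma_m$ is monic of degree $m$, and Lucas' theorem gives
\begin{equation}\label{eq:binomial}
\gamma_m(t+t')=\sum_i\binom mi\gamma_i(t)\gamma_{m-i}(t').
\end{equation}

Let $Q$ be a $k_0$-module. By the projective bundle formula, $\cO_1(Q)$ is the completion of $Q[t]$ at the products of factors $t-w$, with $w\in H^2(BT;\F_p)$. The $\phi_j$ are cofinal among these products. Thus $\cO_1(Q)=\prod_mQ\gamma_m$ in the graded sense, and similarly in several variables. The tensor product of line bundles corresponds to addition of the variables.

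Take for $Q$ the image of $\fa$ in $I/I^2$. By Lemma \ref{lem:additive}, $\Theta$ defines an element of $\cO_2(Q)$. By its definition, it is a normalized symmetric $2$-cocycle. By \eqref{eq:binomial}, the cocycle equations on its coefficients are the same as those for an ordinary power series in the monomial basis. Lazard's symmetric cocycle lemma \cite{Lazard} therefore gives $q_n\in Q$ with
\begin{equation}\label{eq:lazard}
\Theta=\sum_{n\geq1}q_n\sum_{i=1}^n\frac1{d_n}\binom{n+1}i\gamma_i(t)\gamma_{n+1-i}(t'),
\end{equation}
where $d_n$ is the greatest common divisor of the binomial coefficients in the inner sum. Choose homogeneous lifts $y_n\in\fa$ of the $q_n$. Then (2) holds.

Restriction to the trivial group sends $\gamma_m$ to $t^m$ and $\Theta$ to the non-linear part of the universal formal group law. So the $x_n$ span the indecomposables of $MU_*$ modulo $p$, which proves (1).

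Now let $p=2$, and substitute $t'=-t=t$ in \eqref{eq:lazard}. The off-diagonal terms cancel in pairs. The diagonal coefficient $\binom{2i}i/d_{2i-1}$ is odd exactly when $i$ is a power of $2$. This leaves
\[
\Theta(t,-t)=\sum_{k\geq1}q_{2^k-1}\,\phi_{k-1}(t)^2 .
\]
By Lemma \ref{lem:additive}, its coefficients lie in the image $Q_0$ of $\fa_0$ in $I/I^2$. One has $\phi_{k-1}^2=\phi_k+\beta_k\phi_{k-1}$, with $\beta_k\in k_0$ and $\beta_k=0$ for $k>N$. Hence $q_{2^k-1}+\beta_{k+1}q_{2^{k+1}-1}\in Q_0$ for all $k\geq1$. This gives $q_{2^k-1}\in Q_0$ for $k\geq N$, and then for all $k$ by downward induction. The lifts can therefore be chosen to satisfy (3).
\end{proof}

\section{Borel cohomology as a quotient of bordism}
\label{sect:quotient}

\begin{nota}
Put $K=\M/(y_1,y_2,\dots)$, and let $H=F(ET_+,H\Z_{(p)})$ be the $\M$-algebra representing Borel cohomology.
\end{nota}

The $y_n$ vanish in $\pi_*H$ for degree reasons, so Lemma \ref{lem:koszul} gives a unital map $K\to H$. By Proposition \ref{prop:generators}(1), it is an underlying equivalence. The aim of this section is to compare the two sides at finite subgroups.

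\begin{nota}
Let $B\subset T$ be an elementary abelian $p$-group of rank $r$. Choose coordinates $\chi_1,\dots,\chi_N$ on $T$ so that $B$ is the $p$-torsion of the subtorus $T'$ formed by the first $r$ factors. Put $\nu_j=e(\chi_j)$ for $j>r$.

Let $A_B$ and $\bk$ be obtained from $A$ and from the $\bA$-algebra $F(BT'_+,H\F_p)$ by inverting the Euler classes of the characters which are non-trivial on $B$. Then $k_B=\pi_*\bk$ is $\F_p[c_1,\dots,c_r]$ with all non-zero linear forms inverted. Let $J$ be the kernel of the surjection $A_B\to k_B$.
\end{nota}

\begin{lem}\label{lem:conormal}
\
\begin{enumerate}
\item The kernel of $\pi_*\Phi^B\M\to k_B$ is generated by a regular sequence $p,g_1,g_2,\dots$ with $g_i\in\fa\cdot\pi_*\Phi^B\M$. Consequently, $J$ is generated by a regular sequence.
\item The elements $p$, $y_n$ $(n\geq1)$ and $\nu_j$ $(j>r)$ form a $k_B$-basis of $J/J^2$.
\end{enumerate}
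\end{lem}

\begin{proof}
(1) By (M2), the kernel is generated by the regular sequence consisting of $p$ and the following elements:
\begin{itemize}
\item polynomial generators of $MU_*$;
\item the $b_{\chi,1}-1$, and the $b_{\chi,i}$ for $i>1$;
\item the $e_\chi-\sum_{j\leq r}m_je_{\chi_j}$, for the non-trivial characters $\chi=\prod_{j\leq r}\chi_j^{m_j}$ of $B$ other than $\chi_1,\dots,\chi_r$.
\end{itemize}
The listed elements vanish in any quotient over which $\Theta=0$. By Lemma \ref{lem:additive}, they lie in the ideal generated by $\fa$. The statement about $J$ now follows from (M1).

(2) Let $k'$ be the quotient of $A_B/J^2$ by the stated elements. Since $I$ maps into $J$, Proposition \ref{prop:generators}(2) shows that $\Theta=0$ over $k'$. Euler classes in $k'$ are thus additive. As $p$ and the $\nu_j$ vanish, so do the Euler classes of all characters trivial on $B$. Hence $k'$ is a quotient of $\pi_*\Phi^B\M$, and the proof of (1) gives $k'=k_B$. So the stated elements span $J/J^2$.

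For independence, put $y_0=x_0=p$, and let $\Lambda_n$ be the quotient of $MU_*$ by $x_n^2$ and by all $x_i$ with $i\neq n$, $i\geq0$. Completion gives ring maps
\[
\theta_n\colon A\longrightarrow MU^*(BT)\longrightarrow\Lambda_n[c_1,\dots,c_N],\qquad n\geq0 .
\]
The image $\theta_n(I)$ lies in $x_nk_0$, which is concentrated in homological degrees at most $2n$. Thus $\theta_n(y_m)=0$ for $m>n$, and $\theta_n(y_n)=x_n$.

After inverting Euler classes, $\theta_n$ induces a linear map from $J/J^2$ to the conormal module of the ideal $(x_n,c_{r+1},\dots,c_N)$. This module is free over $k_B$ on those generators, and $\nu_j\mapsto c_j$. Applying $\theta_0,\theta_1,\dots$ in turn to a linear relation shows that all its coefficients vanish.
\end{proof}

\begin{thm}\label{thm:quotient}
For $\X$ as in Notation \ref{nota:X} and every $s\geq1$, the map
\[
R\otimes_\M K/p^s\wedge\X\longrightarrow R\otimes_\M H/p^s\wedge\X
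\]
is an equivalence.
\end{thm}

\begin{proof}
By induction it suffices to treat $s=1$. Let $C$ be the cofibre of $K/p\to H/p$; then $p$ acts nilpotently on $C$. Since $X$ has finite isotropy, we must show that $\Phi^B(R\otimes_\M C)=0$ for every finite $B$. By Lemma \ref{lem:koszul}(2), it is enough to find a sequence $g$ in $\fa\cdot\pi_*\Phi^B\M$ with $(\Phi^BC)/(g)=0$.

Suppose that $B$ is not an elementary abelian $p$-group. Then some $\chi^p$ is non-trivial on $B$. The element $g=e(\chi^p)-p\,e(\chi)$ lies in $\fa$, by Lemma \ref{lem:additive}. It acts invertibly on $\Phi^BC$, as required.

Suppose that $B$ is an elementary abelian $p$-group. In the map $K^T/p\to H^T/p$, invert the Euler classes of the characters non-trivial on $B$ and take the Koszul quotient by the $\nu_j$. The result is a unital map from the Koszul quotient on $(p,y_n,\nu_j)$ to $\bk$. By Lemmas \ref{lem:conormal} and \ref{lem:tor}, it becomes an equivalence after tensoring with $\bk$. The $\nu_j$ vanish in $k_B$, so $\bk\otimes_\bA C^T=0$.

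Let $g$ be the sequence of Lemma \ref{lem:conormal}(1). By (M1), the $\bA$-module $\Phi^B\M/(p,g)$ is the Koszul quotient on a regular sequence generating $J$. It is therefore equivalent to $\bk$, by Lemma \ref{lem:koszul}(1). Now \eqref{eq:phi} gives $(\Phi^BC)/(p,g)=0$. Since $p$ acts nilpotently, $(\Phi^BC)/(g)=0$.
\end{proof}

\section{The prime two}
\label{sect:two}

In this section $p=2$, so that $MSO$ is a wedge of Eilenberg--MacLane spectra and the torsion of $MSO_*$ has exponent two. Fix a unital section $s_0\colon H\Z\to MSO$ of the Thom map. We use the following results of Wall \cite{Wall} and Milnor \cite{Milnor}.

\begin{enumerate}
\item[(W1)] The unoriented bordism ring is $\mathfrak N_*=\F_2[z_n\mid n\neq2^k-1]$. The $MSO_*$-module $\pi_*(MSO/2)$ is the subring $\mathfrak W_*$ generated by the $z_n$ with $n$ not a power of $2$ and the classes $z_{2^j}^2=[\C P^{2^j}]$.
\item[(W2)] For $n$ odd, $z_n$ can be taken to be an orientable Dold manifold $(S^a\times\C P^b)/(\Z/2)$ with $b\geq2$. Then $z_{n+1}$ can be taken to be the mapping torus of the orientation-reversing involution induced by a reflection of $S^a$.
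\item[(W3)] The torsion of $MSO_*$ is the image of the Bockstein $\mathfrak W_{*+1}\to MSO_*$, which takes a hypersurface dual to $w_1$.
\item[(W4)] The image of $MU_*\to\mathfrak N_*$ is the subring of squares.
\end{enumerate}

The first lemma is a twisted form of the $2$-primary part of Jung's theorem; see \cite{RS}.

\begin{lem}\label{lem:kernel}
The kernel of $\Omega_n(X_{hT};\sigma)_{(2)}\to H_n(X_{hT};\Z^\sigma_{(2)})$ is spanned by positive classes.
\end{lem}

\begin{proof}
By (W2), a monomial of positive degree in the generators of $\mathfrak W_*$ is a flat bundle over a torus, with psc fibre and isometric holonomy. If the torus is a point, the Bockstein vanishes. Otherwise the Bockstein is represented by the restriction of the bundle to the subtorus on which the coordinates sum to zero. Translation once around the first circle is an orientation-reversing isometry of this hypersurface. By (W3), the torsion of $MSO_*$ thus has a basis of psc manifolds $Q$ with orientation-reversing isometries.

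The cylinder on such an isometry is a null-bordism of $2Q$. It extends $[Q]$ to a map $\Sigma^{\dim Q}S/2\to MSO$. Modulo torsion, $MSO_*$ has a basis of monomials $P$ in the $\C P^{2i}$. Multiplying all these maps by $s_0$ gives a wedge decomposition of $MSO$. The summands of positive degree form the fibre of the Thom map.

The kernel is therefore spanned by two kinds of classes. The first are products $P\times M$ with $\dim P>0$. The second are obtained from $Q\times M$, where $\partial M$ consists of two copies of one singular manifold, by gluing the two boundary components using the isometry of $Q$. Both are flat bundles with psc fibre and isometric holonomy, so both have psc metrics.
\end{proof}

The next result shows that the classes of $K$ can be represented by closed oriented manifolds, compatibly with the singularities. We identify the underlying Borel $T$-spectrum of $K$ with $H\Z$ by the map $K\to H$.

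\begin{prop}\label{prop:lift}
There are a unital $\M$-module map $\varphi\colon K\to\bS\otimes_\M R$ and a map of Borel $T$-spectra $\lambda\colon H\Z\to MSO$ such that:
\begin{enumerate}
\item the Borel map underlying $\varphi$ is the composite of $\lambda$ with the unit $\bS\to\bS\otimes_\M R$;
\item $\lambda$ is a section of the Thom map.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L=\bS/(y_n\mid n\neq2^k-1)$. By Proposition \ref{prop:generators}(3), the $y_{2^k-1}$ vanish in $\pi_*\bS$. Lemma \ref{lem:koszul} thus gives unital maps
\[
K\xrightarrow{\ \kappa\ }L\longrightarrow\bS\otimes_\M R,
\]
of which the second is $\bS$-linear. Let $\varphi$ be the composite. Now pass to Borel $T$-spectra. For (1) it suffices to lift $\kappa\colon H\Z\to L$ through the unit $\iota\colon MSO\to L$.

The $x_{2^k-1}$ map to zero in $\mathfrak N_*$. By (W4), the remaining $x_n$ map to polynomial generators of $\F_2[z_n^2]$. By (W1), $\mathfrak W_*$ is free over this ring. These $x_n$ therefore form a regular sequence on $\pi_*(MSO/2)$. Hence $MSO/2\to L/2$ is surjective on non-equivariant homotopy groups.

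Let $\overline H$ be the cofibre of the unit $S\to H\Z$. By Cartan's calculation, its $2$-local integral homology has exponent two. Use $s_0$ to lift a basis of this homology to classes of order two in $MSO_*(\overline H)$. This gives a map of $MSO$-modules
\[
\bigvee_i\Sigma^{d_i}MSO/2\longrightarrow MSO\wedge\overline H .
\]
Both sides are bounded below and the map is an equivalence after applying $H\Z\otimes_{MSO}-$. So it is an equivalence. Consequently $F(\overline H,Y)\simeq\prod_i\Sigma^{-d_i-1}Y/2$, naturally in the $MSO$-module $Y$. It follows that
\[
\iota_*\colon F(\overline H,MSO)\longrightarrow F(\overline H,L)
\]
is surjective on non-equivariant homotopy groups.

The induced map of homotopy fixed point spectral sequences is thus surjective on $E_2$. The source collapses, because $F(\overline H,MSO)$ is an $MU$-module with trivial action. Hence the target collapses too, and both converge completely. So $\iota_*$ is surjective on the homotopy groups of the homotopy fixed points.

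Both $\kappa$ and $\iota s_0$ are unital, so $\kappa-\iota s_0$ factors equivariantly through $\overline H$. By the surjectivity just proved, it lifts to $MSO$. Adding $s_0$ to this lift gives $\lambda$.

Finally, Borel self-maps of $H\Z$ form the group $H^0(H\Z\wedge BT_+;\Z_{(2)})=\Z_{(2)}$, and so are determined by their effect on $\pi_0$. Since $\lambda$ is unital, (2) follows.
\end{proof}

\section{Positive scalar curvature in large dimensions}
\label{sect:main}

\begin{thm}\label{thm:borel}
Let $X$ be a finite $T$-complex with finite isotropy groups and $\sigma$ a real equivariant line bundle on $X$. For all sufficiently large $n$, every class in $\Omega_n(X_{hT};\sigma)$ is positive.
\end{thm}

\begin{proof}
Let $m$ be the product of the orders of the isotropy groups of the cells of $X$. The cell filtration shows that $m$ annihilates $H_n(X_{hT};\Z^\sigma)$ for $n>\dim X$. Choose $\Xi$ so that it restricts onto the characters of the $m$-torsion subgroup of $T$. On modules of the form $Y\wedge\X$, inverting $u$ then inverts every $u_\chi$.

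Fix a prime $p$. Take the list $Z$ of Notation \ref{nota:psc} twice, and put
\[
F=\s/(Z,Z)\wedge\X,\qquad\text{so that}\qquad F[u^{-1}]=R\otimes_\M(\bS\otimes_\M R)\wedge\X .
\]
For $p=2$, let $\varphi\colon K\to\bS\otimes_\M R$ be the map of Proposition \ref{prop:lift}. For $p$ odd, let $\varphi$ be any unital module map; one exists by Lemma \ref{lem:koszul}(2). Together with the unit of the first factor $R$, the map $\varphi$ induces
\[
\tau\colon H_n(X_{hT};\Z_{(p)}^\sigma)=\pi_{n+N}(K\wedge\X)_\fr\longrightarrow\pi_{n+N}F[u^{-1}]_\fr\xrightarrow{\ \varepsilon\ }\pi_{n+N}F .
\]

We claim that $\tau=0$ for large $n$, with a bound independent of $p$. If $p\nmid m$, the source vanishes for $n>\dim X$. For each of the finitely many other primes, let $p^s$ be the $p$-part of $m$ and put $E=\Sigma^{-1}H/p^s\wedge\X$. This module is small, because $\pi_*(H/p^s)=\Z/p^s[c_1,\dots,c_N]$ and $\M\wedge\X$ is a compact $\M$-module. Theorem \ref{thm:quotient} gives a module map
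\[
E\to R\otimes_\M E\simeq R\otimes_\M\Sigma^{-1}K/p^s\wedge\X\to R\otimes_\M K\wedge\X\xrightarrow{1\otimes\varphi}F[u^{-1}].
\]
The resulting map $\pi_*E_\fr\to\pi_*F$ is the Bockstein followed by $\tau$. By Theorem \ref{thm:detect}, it vanishes in large degrees. The Bockstein is surjective for $n>\dim X$, which proves the claim.

Take $n\geq5$ beyond this bound. A class of $\Omega_n(X_{hT};\sigma)_{(p)}$ which dies in $\pi_*F$ already dies after finitely many $Z_j$ have been killed. By Proposition \ref{prop:geometry}, it lies in the $\Z_{(p)}$-span of the positive classes.

If $p$ is odd, $MU\to MSO$ has a section after localization at $p$. Every class $x\in\Omega_n(X_{hT};\sigma)_{(p)}$ thus comes from $\pi_*(\M\wedge\X)_\fr$. Since $\varphi$ is a unital $\M$-module map, the image of $x$ in $\pi_*F$ lies in the image of $\tau$. It is therefore zero.

If $p=2$, let $h$ be the homology class of $x$, and put $x'=\lambda_*h$. By Proposition \ref{prop:lift}(1), the image of $x'$ in $\pi_*F$ is $\tau(h)=0$. By Proposition \ref{prop:lift}(2), the homology class of $x-x'$ vanishes, so Lemma \ref{lem:kernel} applies to $x-x'$.

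Thus the quotient of $\Omega_n(X_{hT};\sigma)$ by the positive classes vanishes at every prime, and is zero.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a discrete group whose classifying space for proper actions $\underline E\Gamma$ has a model with finitely many orbits of cells. There is an integer $n(\Gamma)$ such that every closed, connected, totally non-spin manifold with fundamental group $\Gamma$ and dimension at least $n(\Gamma)$ admits a psc metric.
\end{thm}

\begin{proof}
The group $\Gamma$ is finitely generated, so there are finitely many orientation characters $w\colon\Gamma\to\{\pm1\}$. Fix one.

By L\"uck and Oliver \cite[Corollary 2.7]{LO}, $\underline E\Gamma$ carries a Hermitian $\Gamma$-vector bundle whose fibres are non-zero multiples of the regular representations of the isotropy groups. Let $N$ be its rank, and let $X$ be the quotient of its frame bundle by the free action of $\Gamma$. Then $X$ is a finite $U(N)$-complex with finite isotropy groups, and $X_{hU(N)}\simeq B\Gamma$. The character $w$ defines an equivariant line bundle $\sigma$ on $X$.

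For a maximal torus $T\subset U(N)$, the space $X$ has the homotopy type of a finite $T$-complex. The map $X_{hT}\to B\Gamma$ is a complex flag bundle. By the projective bundle theorem,
\[
\Omega_n(X_{hT};\sigma)\longrightarrow\Omega_n(B\Gamma;w)
\]
is surjective. So, by Theorem \ref{thm:borel}, every class of $\Omega_n(B\Gamma;w)$ has a psc representative when $n$ is large.

The group $\Omega_n(B\Gamma;w)$ is the bordism group for the tangential structure given by the homotopy pullback $\mathcal B=BO\times_{K(\Z/2,1)}B\Gamma$. Let $M$ be totally non-spin, with fundamental group $\Gamma$ and orientation character $w$. Then $M\to\mathcal B$ is bijective on $\pi_1$, and it is surjective onto $\pi_2\mathcal B=\Z/2$. The bordism theorem states that a closed manifold of dimension at least five with $2$-connected structure map admits a psc metric if it is bordant to a psc manifold; see \cite{GL,RS} and \cite[Theorem 1.5]{EF}. This completes the proof.
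\end{proof}

For a finite group, $\underline E\Gamma$ is a point.

\begin{cor}\label{cor:finite}
For every finite group $\Gamma$, Rosenberg's conjecture for totally non-spin manifolds with fundamental group $\Gamma$ holds in all but finitely many dimensions.
\end{cor}

\begin{rem}
Theorem \ref{thm:main} also applies to hyperbolic groups, to cocompact lattices in connected Lie groups and to mapping class groups; see \cite{Lueck}. In this generality the condition on the dimension cannot be dropped. The totally non-spin manifold $(S^1)^6\#(\C P^2\times S^2)$ has no psc metric, by Schoen and Yau \cite{SY}.
\end{rem}

\appendix
\section{General Koszul results}
\label{sect:koszul}

Let $\mathbf E$ be an $E_\infty$ ring, possibly equivariant, and let $z=(z_1,z_2,\dots)$ be a countable sequence of homotopy classes of even degree. For an $\mathbf E$-module $C$, put
\[
C/(z)=\operatorname{colim}_k\ C\otimes\mathbf E/z_1\otimes\dots\otimes\mathbf E/z_k .
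\]
No regularity is assumed. A map between modules under $\mathbf E$ is \emph{unital} if it commutes up to homotopy with the maps from $\mathbf E$.

\begin{lem}\label{lem:koszul}
\
\begin{enumerate}
\item If the $z_i$ vanish in an $\mathbf E$-algebra $\mathbf E'$, there is a unital map $\mathbf E/(z)\to\mathbf E'$.
\item Suppose that each term of $z$ occurs infinitely often, and that $g$ is a countable sequence in the ideal generated by $z$. Then there is a unital map $\mathbf E/(g)\to\mathbf E/(z)$. Moreover, $C/(g)=0$ implies $C/(z)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), extend the unit over each $\mathbf E/z_i$ and multiply the extensions.

For (2), partition $z$ into sublists $z^{(i)}$, one for each $g_i$, each containing every term. The element $g_i$ annihilates the unit of $\mathbf E/(z^{(i)})$. So there is a unital map $\mathbf E/g_i\to\mathbf E/(z^{(i)})$. The tensor product of these is the required map.

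If $C/(g)=0$, it follows that $C\to C/(z)$ is null. The same holds for every tail of $z$. Hence each finite stage $C/(z_1,\dots,z_k)$ maps trivially to the colimit $C/(z)$, which is therefore zero.
\end{proof}

\begin{lem}\label{lem:tor}
Let $\mathbf E$ be non-equivariant with even homotopy groups. Let $\bk$ be an $\mathbf E$-algebra with $\pi_*\bk=k=\pi_*\mathbf E/J$, where $J$ is generated by a regular sequence. Suppose that $z$ is a sequence in $J$ which gives a basis of $J/J^2$. Then every unital map $\mathbf E/(z)\to\bk$ becomes an equivalence after applying $\bk\otimes_{\mathbf E}-$.
\end{lem}

\begin{proof}
Filter $\mathbf E/(z)$ by exterior degree. The filtration quotients are free, and their homotopy groups form the Koszul complex on $z$. Filter $\bk$ by realizing a free resolution of $k$, as in the construction of the K\"unneth spectral sequence. By freeness of the first complex and exactness of the second, the given map lifts to a filtered map.

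After tensoring with $\bk$, the map on $E^2$-terms is
\[
\Lambda^*_k\Bigl(\bigoplus_ik\,z_i\Bigr)\longrightarrow\operatorname{Tor}_*^{\pi_*\mathbf E}(k,k)=\Lambda_k^*(J/J^2).
\]
A chain map from the Koszul complex to a resolution of $k$ is determined up to homotopy by its effect on $H_0$. The displayed map is therefore the exterior algebra on $z_i\mapsto[z_i]$, and is an isomorphism. Both filtrations are exhaustive and bounded below, so the map of abutments is an isomorphism.
\end{proof}

\end{document}
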